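# The Complexity of Holant Problems over Finite Domains with Complex Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a dichotomy for Holant problems over all finite domains. For every finite set $\mathcal F$ of functions with algebraic complex values, $\mathrm{Holant}(\mathcal F)$ is #P-hard or belongs to $\mathrm{FP}^{\mathrm{NP}\cap\mathrm{coNP}}$. The functions need not be symmetric, and no auxiliary functions are assumed. Unless $\mathrm P^{\#\mathrm P}=\mathrm{NP}=\mathrm{coNP}$, the theorem determines exactly which Holant problems are #P-hard. We do not prove that the remaining problems lie in FP.

The dividing line is the Idempotence condition, a non-commutative form of the Block-rank-one condition of Lin and Wang. It applies to complex weights because every instance degenerates, without changing its value, to one whose gadgets are closed under conjugation up to limits.

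## 1 Introduction

Exact counting is well understood for constraint satisfaction. Bulatov [Bul] and Dyer and Richerby [DR] classified the unweighted #CSP over every finite domain, and Cai and Chen [CC] extended the classification to complex weights. Holant problems [CLX1] form a larger class, which contains perfect matchings, edge colorings and the contraction of tensor networks. Which of them are #P-hard?

Let $\mathcal F$ be a finite set of functions over $[q]$. An instance $\Omega$ of $\mathrm{Holant}(\mathcal F)$ is a graph in which each vertex $v$ carries a function $f_v\in\mathcal F$ of its incident edges. The output is
$$Z(\Omega)=\sum_{\sigma:E\to[q]}\ \prod_v f_v(\sigma|_{E(v)}).$$

For $q=2$, dichotomies were proved for symmetric functions [CGW1], non-negative functions [LW], real functions [SC], conjugate-closed sets [GST], and recently all complex functions [LMW]. An intermediate step was an $\mathrm{FP}^{\mathrm{NP}}$ versus #P dichotomy for weighted Eulerian orientations [MWX].

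Much less is known for $q>2$. Cai, Guo and Williams [CGW2] treated one ternary function invariant under all permutations of the domain. With all unary functions available, Cai and Ihm [CI], extending [CLX2], treated sets of symmetric functions for $q=3$. Under the same assumption, Li [Li] treated one real symmetric ternary function for $q=4$.

We answer the question for every $q$ and every finite $\mathcal F$ (Theorem 6.3). A problem that is not shown to be #P-hard has polynomial-size certificates for its exact value. In particular, it is not NP-hard unless $\mathrm{NP}=\mathrm{coNP}$. This falls short of a deterministic polynomial-time algorithm, and on the classes they cover, the earlier results give more explicit criteria.

The approach comes from Lin and Wang [LW]. They require every matrix defined by an instance to be *block-rank-one*, meaning that any two rows are linearly dependent or orthogonal. A violation is turned into a hardness proof through a Gram matrix, and the absence of violations forces structure. A positive semidefinite doubly stochastic matrix is block-rank-one exactly when it is idempotent. We impose idempotence on the non-commutative analogues of these matrices, and the proof has two parts.

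**I. The condition holds.** Each instance reduces to a sum over discrete labels, and each summand is a product of traces and a stabilizer amplitude. A Mal'tsev operation on the labels lets us evaluate the sum.

**II. The condition fails.** A Lie algebra argument produces a classical matrix that is not block-rank-one, and the problem is #P-hard.

Gram matrices need complex conjugates, which $\mathcal F$ may not provide. We therefore impose the condition separately on each instance, after moving the instance to a closed orbit under changes of basis. Closed orbits were used for tensor networks in [AMN] and for Holant problems in [CY]. The point here is that the orbit of a single instance stays closed under all tensor powers. This makes the conjugate of every gadget a Zariski limit of gadgets.

Section 2 collects definitions and known results, and Section 3 constructs the conjugates. Sections 4 and 5 prepare Part II. Section 6 states the dichotomy, finishes Part II, and proves Part I.

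## 2 Preliminaries

Numbers are algebraic complex numbers unless a finite field is named. The values of $\mathcal F$ lie in a number field $K$. Constants and polynomial bounds may depend on $\mathcal F$, and $n$ denotes the number of edges of an instance. The words *closed*, *closure* and *dense* refer to the Zariski topology. Reductions $\le_{\mathsf T}$ are polynomial-time Turing reductions.

### 2.1 Networks and Gates

A *network* $N$ is a finite graph, possibly with loops and parallel edges, with the following data. Each edge $e$ has two *legs* $h,\bar h$ carrying dual vector spaces $V_h=V_e$ and $V_{\bar h}=V_e^*$. Each vertex $v$ has a tensor $f_v$ in the tensor product of the spaces of its legs. Contracting all edges gives $Z(N)$. A Holant instance is a network with $\dim V_e=q$.

Let $\mathcal G$ be a finite list of tensors on these spaces. A *$\mathcal G$-gate* is built from copies of members of $\mathcal G$ and identity maps by tensor products, reordering, and contractions of $V_e$ with $V_e^*$. Spaces of different edges are different types and are never contracted with each other. A gate is *complete* if it has no free legs, and $\mathrm{Holant}(\mathcal G)$ is the problem of evaluating complete gates.

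We also write $N$ for the list $(f_v)$. If $\Omega$ is an instance of $\mathrm{Holant}(\mathcal F)$, then $\mathrm{Holant}(\Omega)\le_{\mathsf T}\mathrm{Holant}(\mathcal F)$.

Choose a basis of each $V_e$, give its vectors integer weights, and give the dual basis the opposite weights. Suppose every nonzero entry of every $f_v$ has total weight at least $0$. Deleting the entries of positive weight is a *degeneration*. Every term of a complete gate has total weight $0$, so a degeneration preserves the values of all complete gates. This holds over any field.

The *support* of a tensor on a set of legs is the column space of the matrix whose rows are indexed by those legs. The tensor is *concise* on a leg if its support there is the whole space.

### 2.2 Invariant Theory

Given Hermitian inner products, let $t^\dagger$ be the conjugate of $t$, regarded as a tensor on the dual spaces. For operators we identify it with the adjoint. The *marginal* of $t$ on a set of legs is obtained from $t\otimes t^\dagger$ by contracting all other legs.

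A list is *critical* if, for each $e$, the sum of its marginals on legs of type $V_e$ is the transpose of the corresponding sum for $V_e^*$. For a network this says that $\rho_h=\rho_{\bar h}^{\mathsf T}$, where $\rho_h$ is the marginal of $f_v$ on $h$.

The group $G=\prod_e\mathrm{GL}(V_e)$ acts on lists. We use the following facts. See [PV] for (a) and (b), and [Sch] for their connection with gates.

**Theorem 2.1.**

(a) Two lists with closed orbits lie in the same orbit if all corresponding complete gates have equal values.

(b) If a list has a closed orbit, its stabilizer $H$ is reductive, and its gates span the tensors fixed by $H$.

(c) (Kempf and Ness [KN].) A list has a closed orbit if and only if it is critical for some inner products. In that case $H$ is closed under adjoints.

(d) (Kempf [Kem].) Let $x$ be a list over $K$, and let $\varphi$ be an equivariant polynomial map over $\mathbb Q$ into a representation of $G$. Suppose $\varphi(x)\ne0$ and $\varphi$ vanishes somewhere on $\overline{Gx}$. Among weighted bases in which $x$ has only non-negative weights, maximize the least weight of $\varphi(x)$ divided by the Euclidean norm of the weights. The maximum is attained and positive. Up to scaling, all maximizers define the same weighted flags, and these are defined over $K$.

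The inner products in (c) can be taken algebraic, since the real algebraic numbers form a real closed field.

### 2.3 Interpolation and Known Results

The following form of interpolation also appears in [Li].

**Lemma 2.2.** Let $S\subseteq\mathcal G$ be a set of operators on one space, and let $b$ lie in the closure of the semigroup they generate. Then $\mathrm{Holant}(\mathcal G\cup\{b\})\le_{\mathsf T}\mathrm{Holant}(\mathcal G)$.

*Proof.* If $b$ occurs $m$ times, the value is linear in $b^{\otimes m}$. This tensor lies in the span of the $s^{\otimes m}$, where $s$ ranges over products of members of $S$. The span has dimension polynomial in $m$. Find a basis by extending products one factor at a time and keeping those that enlarge the span. Express $b^{\otimes m}$ in this basis and query the oracle once for each basis element. ∎

**Theorem 2.3** (Bulatov and Grohe [BG])**.** If $J$ is a symmetric matrix with positive entries and rank at least $2$, computing $\sum_x\prod_{uv\in E}J(x_u,x_v)$ for a given graph is #P-hard.

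A map $\Phi(a)=\sum_iM_iaM_i^\dagger$ is called *completely positive*. It is *unital* if $\Phi(1)=1$.

**Theorem 2.4** (Kribs [Kri])**.** If such a map is unital and trace preserving, its fixed points are the operators commuting with all $M_i$ and $M_i^\dagger$.

A *Mal'tsev operation* satisfies $m(a,a,b)=m(b,a,a)=b$. Consider a relation on bounded domains that is invariant under given Mal'tsev operations, one for each coordinate. A *frame* is a subset of linear size with the following property. Whenever two tuples of the relation agree before coordinate $i$ and have values $a,b$ there, possibly equal, the frame also contains such a pair.

**Theorem 2.5** (Bulatov and Dalmau [BD])**.** A frame generates its relation. Given a frame, one can in polynomial time test membership and compute a frame for the intersection with an invariant constraint of bounded arity.

### 2.4 Heights

Heights are absolute logarithmic heights. Effective quantifier elimination [BPR, Chapter 14] gives the following bound.

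**Theorem 2.6.** Suppose a finite set is defined by a formula with $O(1)$ quantifier blocks and $\mathrm{poly}(n)$ variables. Suppose the number, degrees and bit lengths of its integer polynomials are at most $2^{\mathrm{poly}(n)}$. Allow $\mathrm{poly}(n)$ algebraic parameters of degree $2^{\mathrm{poly}(n)}$ and height at most $h$. Then the points of the set have height at most $2^{\mathrm{poly}(n)}(h+1)$.

A collection of numbers is *small* if its heights are at most $2^{\mathrm{poly}(n)}$ and it lies in a number field of degree $2^{\mathrm{poly}(n)}$ whose residue fields have bounded degree over their prime fields.

The condition on the field survives the simultaneous adjunction of polynomially many numbers of bounded degree over it, because the resulting Galois group has bounded exponent. The roots of unity in such a field have bounded order. Indeed, if their order is $m$, then $(\mathbb Z/m)^\times$ has bounded exponent.

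## 3 Cores and Realizability

A *core* of an instance $\Omega$ is a critical network of nonzero tensors, concise on every leg, obtained from $\Omega$ by degenerations and by discarding unused basis vectors. A core $N$ satisfies $Z(N)=Z(\Omega)$ and $\mathrm{Holant}(N)\le_{\mathsf T}\mathrm{Holant}(\mathcal F)$.

**Lemma 3.1.** Polynomially many degenerations over $K$ take $\Omega$ to a network that either has a zero tensor or yields a core after discarding basis vectors. The weights have polynomially many bits, and the bases are small.

*Proof.* Suppose the current network $x$ has an orbit of dimension $r$ that is not closed. Let $\varphi(x)$ be the vector of $r\times r$ minors of the map $\xi\mapsto\xi\cdot x$ on the Lie algebra of $G$. It vanishes on the boundary of the orbit. Theorem 2.1(d) gives a degeneration over $K$ that lowers the orbit dimension.

Up to scaling, the optimal weights form the shortest vector of a polyhedron of polynomial dimension defined by polynomially bounded integers. So they have polynomially many bits. With these weights fixed, the optimal flags are the unique solution of two sets of equations: the entries of $x$ of negative weight vanish, and so do the entries of $\varphi(x)$ below the optimal weight. By Theorem 2.6, one step multiplies heights by at most $2^{\mathrm{poly}(n)}$.

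After polynomially many steps the orbit is closed, so the network is critical for some inner products. Since $\rho_h=\rho_{\bar h}^{\mathsf T}$, the supports on $h$ and $\bar h$ pair nondegenerately. Restricting to these supports gives a core, unless some tensor is zero. ∎

For a finite list $\mathcal G$, let $\mathsf C(\mathcal G)$ be the closure, in each tensor space, of the scalar multiples of $\mathcal G$-gates. This family is closed under forming gates.

**Lemma 3.2.** If $N$ is a core, then $\mathsf C(N)$ is closed under $\dagger$.

*Proof.* Fix $D\ge1$. The network with spaces $V_e^{\otimes D}$ and tensors $f_v^{\otimes D}$ has marginals $\rho_h^{\otimes D}$, so it is critical. Its gates are the tensors $t^{\otimes D}$, where $t$ is an $N$-gate. By Theorem 2.1(b) and (c), their span is closed under $\dagger$. Hence every homogeneous polynomial of degree $D$ that vanishes on the $N$-gates also vanishes on their conjugates. This holds for every $D$. ∎

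A *system* is a family $\mathsf C(\mathcal G)$ that is closed under $\dagger$. Its members are called *realizable*. This includes limits, so realizability does not by itself give a reduction.

A subspace is realizable if its orthogonal projection is. Tensors on realizable subspaces are extended by zero. An *algebra* means a unital subalgebra of $\mathrm{End}(X)$ that is closed under adjoints. It carries the trace inner product.

**Lemma 3.3.** The following hold in every system.

(a) If $a$ is realizable and positive semidefinite, then $a^s$, taken on the image of $a$, is realizable for every rational $s$. Images of realizable maps and intersections of realizable subspaces are realizable.

(b) The invertible realizable operators on a realizable space $X$ form an algebraic group $\Gamma(X)$, which is closed under adjoints.

(c) The commutant and center of a realizable algebra are realizable. So is the algebra generated by finitely many realizable subspaces containing $1$.

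(d) Let $L$ be a commutative realizable algebra with minimal projections $\Pi_x$, and put $e_x=\Pi_x/\|\Pi_x\|$. All equality tensors in the basis $(e_x)$ are realizable, with any choice of primal and dual legs. So is the map $e_x\mapsto\Pi_x$.

*Proof.* A closed semigroup of invertible matrices is a group, which gives (b).

On the image of $a$, the closure of its powers contains every diagonal matrix satisfying the multiplicative relations of its eigenvalues. In particular it contains $a^s$. The projection onto the image of $t$ is $(tt^\dagger)^0$, and the projection onto an intersection is $\lim_j(PQP)^j$. This proves (a).

If $(b_j)$ is an orthonormal basis of an algebra, its commutant is the image of $c\mapsto\sum_jb_jcb_j^\dagger$. The span of the products of two realizable subspaces is also an image. This proves (c).

For (d), multiplication $\mu$ on $L$ is realizable, and $\mu^\dagger(\mu\mu^\dagger)^{-1/2}$ is the copying map $e_x\mapsto e_x\otimes e_x$. This map and its adjoint generate all equalities. Finally, $(\mu\mu^\dagger)^{-1/2}e_x=\Pi_x$. ∎

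We call $L$ a *label space* and the indices $x$ its *labels*. A tensor product of label spaces is a label space. Adjoining one $\Pi_x$ to the generators is called *pinning*, and it gives another system. An *extension* of a core $N$ is a system obtained from $\mathsf C(N)$ by finitely many pinnings, possibly none.

## 4 When a Non-trivial Angle Appears

In Sections 4 and 5, $N$ is a core and $\mathrm{Holant}(N)$ is **not** #P-hard.

A family of vectors is *block-rank-one* if any two members are linearly dependent or orthogonal. A label space is block-rank-one if every realizable map sends its basis $(e_x)$ to such a family. We show that all label spaces have this property. The main work is to turn limits into reductions.

A system is *reachable* if it equals $\mathsf C(\mathcal G)$ for some $\mathcal G$ with $\mathrm{Holant}(\mathcal G)\le_{\mathsf T}\mathrm{Holant}(N)$. Fix such a $\mathcal G$. The *available* tensors form the smallest family that contains $\mathcal G$ and is closed under scalars, gates, and closures of finitely generated semigroups. They are dense among the realizable tensors. By Lemma 2.2, the Holant problem of any finite list of available tensors reduces to $\mathrm{Holant}(N)$.

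**Lemma 4.1.** The following hold in a reachable system.

(a) Let $e$ be an available idempotent. Let $\Gamma$ be the group of realizable operators $t=ete$ that are invertible on $\operatorname{im}e$. Then every element of $\overline\Gamma$ is available.

(b) Every realizable space $X$ is isomorphic to the image of an available idempotent, through realizable maps in both directions.

*Proof.* (a) The available elements form a dense subgroup of $\Gamma$. Choose a finitely generated subgroup of it whose closure has maximum dimension, and let $\Gamma_1$ be the identity component of that closure. By maximality, $\Gamma_1$ contains the scalars, and every available element of $\Gamma$ normalizes $\Gamma_1$ and has finite order modulo $\Gamma_1$. So $\Gamma_1$ is normal in $\Gamma$.

Fix a faithful representation of $\Gamma/\Gamma_1$. The invertible operators $ege$, with $g$ a gate, give a dense set of torsion matrices over one number field. Their orders are bounded. Thus $\Gamma/\Gamma_1$ has finite exponent and is finite. It follows that finitely many available elements generate a dense semigroup in $\Gamma$.

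(b) Choose an available idempotent $e$ of minimum rank for which there are realizable maps $a:X\to\operatorname{im}e$ and $b:\operatorname{im}e\to X$ with $ba=1$. The identity of the ambient space is a candidate. Put $p=ab$. If $p\in\overline\Gamma$, then $p$ is available and we are done.

Otherwise $p$ lies in an irreducible component of $e\,\mathsf C(\mathcal G)\,e$ whose members are all singular on $\operatorname{im}e$. By density, this component contains an available $t$ with $bta$ invertible. The open condition $\operatorname{rank}(tst)=\operatorname{rank}t$ holds for $s=t^\dagger$, so it holds for some available $s$.

Now $ts$ is invertible on $\operatorname{im}t$. The closure of its powers therefore contains an idempotent $e'$ with image $\operatorname{im}t$. The maps $ta$ and $(bta)^{-1}be'$ show that $e'$ is a candidate of smaller rank, a contradiction. ∎

We will repeatedly use the following observation.

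$(\ast)$ On a block-rank-one label space, a realizable non-negative matrix sufficiently close to a fixed positive diagonal matrix is diagonal.

Indeed, its rows are independent, hence orthogonal, and its diagonal entries are positive.

**Lemma 4.2.** In a reachable system, pinning a label of a block-rank-one label space $L$ gives a reachable system.

*Proof.* Let $c$ be the copying tensor of $L$, and let $t$ be a realizable tensor close to $c$. Apply $(\ast)$ to the matrices $\sum_z|t(x,y,z)|^2$ and $\sum_y|t(x,y,z)|^2$. It follows that $t$ is supported on $x=y=z$. The same then holds throughout each irreducible component containing $c$.

Use Lemma 4.1(b) to identify $L$ with the image of an available idempotent. By density, some weighted copying tensor with all weights nonzero is available. The diagonal matrix of these weights is realizable and invertible, so Lemma 4.1(a) removes the weights. Thus $c$ is available. The same argument applies to $c^\dagger$, so all equalities on $L$ are available.

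Adjoin the vector $e_x$ to $\mathcal G$, using this identification. The resulting closure is the pinned system. In an instance, replace all occurrences of $e_x$ by one equality tensor with a single free leg. This gives an available covector $z$, and the value of the instance is $z(e_x)$.

The system is closed under $\dagger$, so gates separate the elements of the span of the realizable covectors. Hence there is a fixed linear combination $u$ of gates such that $z(e_x)=z(u)$ for every realizable $z$. A constant number of oracle calls computes $z(u)$. ∎

**Lemma 4.3.** Every label space in every extension of $N$ is block-rank-one.

*Proof.* By Lemma 4.2 it suffices to prove this for reachable systems. Among all reachable systems, take a counterexample $L$ with the fewest labels, and let $g$ be a realizable map witnessing it. All vectors $g(e_x)$ are nonzero, since otherwise the labels with $g(e_x)\ne0$ give a smaller counterexample.

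The matrix $J(x,y)=|\langle g(e_x),g(e_y)\rangle|^2$ is realizable and positive semidefinite, with positive diagonal and rank at least $2$. Its nonzero entries define a graph on the labels. A sufficiently high power $J'$ of $J$ is positive within each connected component and zero between components.

Regard $J'$ as a diagonal operator on $L\otimes L$. Its zeroth power is the indicator of lying in the same component. Therefore the sums of the $\Pi_x$ over components span a label space $L'$.

The two offending labels lie in one component, so $L'$ has fewer labels than $L$ and is block-rank-one. If there is more than one component, pin the offending one by Lemma 4.2. This gives a smaller counterexample.

Thus all entries of $J'$ are positive, and it defines an invertible diagonal operator on $L\otimes L$. By Lemma 4.1 this operator is available, after identifying $L$ with the image of an available idempotent. Given a graph, take one copy of $L$ for each vertex, apply the operator for each edge, and take the trace. This computes the #P-hard sum of Theorem 2.3, a contradiction. ∎

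## 5 On Operators with a Spectral Gap

The next lemma finds labels even when no commutative algebra is given.

**Lemma 5.1.** In an extension of $N$, let $\Phi$ be a realizable positive semidefinite operator on a realizable algebra $\mathcal M$. Suppose $\Phi$ commutes with taking adjoints, $\Phi(1)=1$, and all eigenvalues on $1^\perp$ are less than $1$. Then $\Phi$ has rank one.

*Proof.* Suppose not. Scale inner products so that the identity element has norm one. Call a realizable subspace $W\subseteq\mathcal M\otimes\mathcal M$ containing $1$ *flexible* if both of the following hold.

1. Some realizable positive definite operator $\Lambda$ on $W$ fixes $1$ and has all other eigenvalues less than $1$.
2. Some sequence of realizable operators $g_j$ on $W$ tends to the identity and satisfies $g_j(1)\notin\mathbb C1$.

For $w\in W$, let $L_w$ be left multiplication by $w$ followed by projection to $W$. Note that $L_1$ is the identity and $L_w(1)=w$.

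The image of $\Phi\otimes\Phi$ is flexible. For the first property take $\Lambda=\Phi\otimes\Phi$. For the second, let $(u_i)$ be an orthonormal eigenbasis of $\Phi$ with eigenvalues $\mu_i$. The vectors $r_j=\sum_i\mu_i^j\,u_i\otimes u_i^\dagger$ are rearrangements of $\Phi^j$, so they are realizable. They tend to $1$ without being proportional to it, and we take $g_j=L_{r_j}$.

Choose a flexible $W$ of minimum dimension over all further extensions. We first construct a non-scalar realizable algebra on $W$ that commutes with $\Lambda$.

Let $w_0=1,w_1,\dots$ be an orthonormal eigenbasis of $\Lambda$ with eigenvalues $\lambda_i$, and put $L_i=L_{w_i}$. Let $I$ index the second largest eigenvalue $\lambda$. The realizable operators
$$\sum_i\lambda_i^j\,L_i\otimes L_i^\dagger=1+\lambda^j\sum_{i\in I}L_i\otimes L_i^\dagger+o(\lambda^j)$$
show that $\sum_{i\in I}L_i\otimes L_i^\dagger$ lies in the Lie algebra of $\Gamma(W\otimes W)$.

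This Lie algebra is invariant under conjugation by $\Lambda\otimes1$. Hence it contains $k=\sum_{i\in I}A_i\otimes L_i^\dagger$, where $A_i$ is the component of $L_i$ satisfying $\Lambda A_i\Lambda^{-1}=\lambda A_i$. Each $A_i$ is nilpotent, and it is nonzero because $A_i(1)=w_i$.

On $W^{\otimes3}$, place $k$ on the first and second factors and $k^\dagger$ on the first and third. Their commutator is
$$c=\sum_{i,l\in I}[A_i,A_l^\dagger]\otimes L_i^\dagger\otimes L_l .$$
It lies in the Lie algebra of the centralizer of $\Lambda\otimes1\otimes1$ in $\Gamma(W^{\otimes3})$. The operators $1\otimes1$ and $L_i^\dagger\otimes L_l$ are linearly independent, and $[A_i,A_i^\dagger]$ is nonzero and traceless. So $c$ is not of the form $a\otimes1+1\otimes b$ on $W\otimes W^{\otimes2}$.

Consequently a generic element $g$ of the identity component of this centralizer is not a product $a\otimes b$. Its partial trace $s$ over $W^{\otimes2}$ is invertible. Let $S\subseteq\mathrm{End}(W)$ be the support of $g$ on the first factor. It is realizable, contains $s$, has dimension at least $2$, and commutes with $\Lambda$. The algebra $\mathcal N$ generated by $s^{-1}S$ is the one we wanted.

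Since $1$ spans an eigenspace of $\Lambda$, it is a common eigenvector of $\mathcal N$. Let $\Pi_x$ be the minimal central projections of $\mathcal N$, and let $\Pi$ be the one that fixes $1$. The algebra acts by scalars on $\Pi W$, so $\Pi W\ne W$.

By Lemma 4.3 and $(\ast)$, the matrix $\|\Pi_xg_j\Pi_y\|^2$ is diagonal for large $j$. Thus both $g_j$ and $\Lambda$ preserve $\Pi W$. After pinning $\Pi$, the smaller space $\Pi W$ is flexible, a contradiction. ∎

## 6 The Dichotomy

### 6.1 The Idempotence Condition

We impose the following condition on $\mathcal F$.

> **Idempotence:** In every extension of every core of an instance of $\mathrm{Holant}(\mathcal F)$, and for every realizable space $X$, each realizable operator on $\mathrm{End}(X)$ that is completely positive, unital and positive semidefinite is idempotent.

Here positive semidefiniteness refers to the trace inner product on $\mathrm{End}(X)$. The condition also covers such operators on a realizable algebra, by composing with the projection onto that algebra.

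**Lemma 6.1.** If $\mathcal F$ violates the Idempotence condition, then $\mathrm{Holant}(\mathcal F)$ is #P-hard.

*Proof.* Suppose the problem is not #P-hard, so that Sections 4 and 5 apply to every core. Let $\Phi$ be an operator as in the condition. It preserves traces, and its eigenvalues lie in $[0,1]$. By Theorem 2.4 its fixed points form an algebra $\mathcal A$, which is realizable as the image of $\lim_j\Phi^j$.

Let $\Pi_x$ be the minimal central projections of $\mathcal A$. The map $\Phi$ preserves each block $\Pi_x\mathrm{End}(X)\Pi_y$. The traces of $\Phi^j$ on these blocks form a realizable non-negative matrix that tends to a positive diagonal matrix. By $(\ast)$, $\Phi$ vanishes on the blocks with $x\ne y$.

Now pin $x$. Write $\mathrm{End}(\Pi_xX)=\Pi_x\mathcal A\otimes\mathcal M$, where $\mathcal M$ is the commutant. On this block $\Phi=\mathrm{id}\otimes\Phi|_{\mathcal M}$, and $\Phi|_{\mathcal M}$ fixes only scalars. It has rank one by Lemma 5.1. Hence $\Phi$ is idempotent. ∎

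The rest of this section proves the other direction.

**Lemma 6.2.** If $\mathcal F$ satisfies the Idempotence condition, there is a nondeterministic polynomial-time machine that accepts every instance $\Omega$ and outputs $Z(\Omega)$ on every accepting path.

Each bit of $Z(\Omega)$ is then decidable in $\mathrm{NP}\cap\mathrm{coNP}$. The two lemmas give the main theorem.

**Theorem 6.3.** Let $\mathcal F$ be a finite set of algebraic complex-valued functions over a finite domain. If $\mathcal F$ satisfies the Idempotence condition, then $\mathrm{Holant}(\mathcal F)\in\mathrm{FP}^{\mathrm{NP}\cap\mathrm{coNP}}$. Otherwise $\mathrm{Holant}(\mathcal F)$ is #P-hard.

The same proof covers bipartite problems $\mathrm{Holant}(\mathcal F\mid\mathcal G)$, because the complete gates of a bipartite instance are bipartite.

From now on, $\mathcal F$ satisfies the condition and $N$ is a core given by Lemma 3.1.

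### 6.2 Sliding

A family of tensors $(g_x)$ is *labelled* if $e_x\mapsto g_x\otimes g_x^\dagger$ is realizable on some label space. Gates formed from labelled families, their conjugates and realizable tensors are again labelled families. Indices may be repeated in such a gate.

**Lemma 6.4.** Every labelled family is block-rank-one.

*Proof.* Discard the zero members. The matrix
$$J(x,y)=\frac{|\langle g_x,g_y\rangle|^2}{\|g_x\|^2\|g_y\|^2}$$
is realizable and positive semidefinite, with unit diagonal. Entrywise multiplication by $J$ is therefore completely positive and unital. Its eigenvalues are the entries of $J$, which are non-negative. By Idempotence, these entries are $0$ or $1$. ∎

An operator $a$ on some legs of a tensor $\psi$ *slides* to other legs if $a\psi=b\psi$ for an operator $b$ on those legs. The next proof uses the recovery map of Petz [Pet]. The resulting decompositions resemble those of Bravyi and Vyalyi [BV].

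**Lemma 6.5.** Let $\psi\in A\otimes B\otimes C$ be realizable and concise on $A$, with marginal $\rho$ on $A$. The operators on $A$ that slide to $B$ form a realizable algebra $\mathcal E$, and
$$\{\operatorname{tr}_{BC}(b\,\psi\psi^\dagger):b\in\mathrm{End}(B)\}=\mathcal E\rho .$$

*Proof.* First suppose $\rho=1$. Write $\psi=\sum_iK_i\otimes c_i$, with $(c_i)$ orthonormal and $K_i:B^*\to A$. Put
$$\sigma=\sum_iK_i^\dagger K_i,\qquad T(b)=\sum_iK_i\sigma^{-1/4}b\,\sigma^{-1/4}K_i^\dagger .$$
The partial traces in the statement form the space $\Sigma=\operatorname{im}T$. We have
$$TT^\dagger(a)=\sum_{i,j}M_{ij}aM_{ij}^\dagger,\qquad M_{ij}=K_i\sigma^{-1/2}K_j^\dagger .$$
This map is unital, hence idempotent. By Theorem 2.4, $\Sigma$ is the commutant of the $M_{ij}$. So it is a realizable algebra, and it commutes with $\sum_lM_{il}M_{lj}=K_iK_j^\dagger$.

If $a\in\Sigma$, put $b=\sigma^{-1}\sum_jK_j^\dagger aK_j$. Then $bK_l^\dagger=K_l^\dagger a$, and hence $K_ibK_l^\dagger=aK_iK_l^\dagger$ for all $i,l$. Both $K_ib$ and $aK_i$ vanish on $\ker\sigma$, so they are equal and $a$ slides. Conversely, $aK_i=K_ib$ implies $a=\sum_iK_ibK_i^\dagger\in\Sigma$.

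In general, apply this to $\rho^{-1/2}\psi$. We obtain $\mathcal E=\rho^{1/2}\Sigma\rho^{-1/2}$ and the displayed formula. It remains to show that $\rho^{1/2}$ normalizes $\Sigma$.

If $P,Q$ project onto realizable algebras on $A$, then $PQP$ is idempotent by the condition, so $P$ and $Q$ commute. Hence there are only finitely many such algebras. The closure of the powers of $\rho$ in $\mathrm{GL}(A)$ is a torus. Its torsion elements are unitary, so they permute these algebras. They form a divisible group, so they fix each one. They are also dense in the torus, which contains $\rho^{1/2}$. ∎

Two sets of legs are *independent* in a nonzero tensor if their joint marginal is a tensor product. We need a version of Lemma 6.5 in which the factors vary with a label.

**Lemma 6.6.** Let $g=\bigoplus_xg_x$ be a realizable vector in $X=\bigoplus_xA_{y(x)}\otimes B_x\otimes C_x$. Suppose $\mathcal A=\bigoplus_y\mathrm{End}(A_y)$ and $\mathcal B=\bigoplus_x\mathrm{End}(B_x)$ are realizable algebras on $X$, and no nonzero element of $\mathcal A$ annihilates $g$. Then
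$$\mathcal E=\{a\in\mathcal A:ag\in\mathcal Bg\}=\bigoplus_y\mathcal E_y$$
is a realizable algebra. If $\mathcal E_y$ consists of scalars, then in every nonzero $g_x$ with $y(x)=y$, the factor $A_y$ has an invertible marginal and is independent of $B_x$.

*Proof.* Take orthonormal bases $(a_i)$ of $\mathcal A$ and $(b_j)$ of $\mathcal B$, and form the realizable tensor
$$\psi=\sum_{i,j}a_i^\dagger\otimes b_j^\dagger\otimes a_ib_jg\in\mathcal A\otimes\mathcal B\otimes X .$$
Computing with matrix units shows that $\psi$ is a sum over $x$ of the following tensors, up to positive constants. The factors $A_{y(x)},B_x,C_x$ of $g_x$ sit in the first, second and third legs. The column indices of $\mathcal A$ and $\mathcal B$ are joined to the third leg by identity tensors. Different $x$ are orthogonal in both the second and the third leg.

Right multiplications on $\mathcal A$ and $\mathcal B$ therefore slide to the third leg. An operator sliding between the first two legs commutes with them on the supports. So the operators that slide from the first leg to the second are exactly the left multiplications by $\mathcal E$.

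Apply Lemma 6.5. If $\mathcal E_y$ is scalar, take $b$ supported on the block $x$. All partial traces $\operatorname{tr}_{B_xC_x}(b\,g_xg_x^\dagger)$ are then multiples of one invertible matrix, which is the last assertion. ∎

A *chart* on an edge is an orthogonal decomposition
$$V_e=\bigoplus_{y\in I_e}V_{y,1}\otimes\cdots\otimes V_{y,r}$$
for which each algebra $\mathcal A_i=\bigoplus_y\mathrm{End}(V_{y,i})$ is realizable. The common center of these algebras is a label space with labels $I_e$. The factors $V_{y,i}$ are called *parts*. The opposite leg gets the dual chart. A choice $x$ of labels on the legs of $v$ selects a block $f_{v,x}$, which is a tensor on parts.

**Lemma 6.7.** There are charts, given by small bases, with the following property. In every nonzero $f_{v,x}$, each part $\alpha$ has an invertible marginal. Moreover, for every partition $(S,S')$ of the other parts, $\alpha$ is independent of $S$ or of $S'$.

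*Proof.* Start with the trivial charts. At a vertex, choose an algebra $\mathcal A_i$ on one leg and a set $S$ of the remaining chart algebras at that vertex. Let $\mathcal B$ be generated by $S$ and all labels at the vertex. Lemma 6.6 gives a realizable algebra $\mathcal E\subseteq\mathcal A_i$.

If the center of $\mathcal E$ refines the labels, restart the chart on that edge with these finer labels and $r=1$. Otherwise, if some $\mathcal E_y$ is neither scalar nor full, replace $\mathcal A_i$ by $\mathcal E$ and its commutant in $\mathcal A_i$.

The first step increases the number of labels. The second keeps the labels and increases the number of parts of dimension greater than one. So each edge changes only $O(1)$ times.

At the end, every $\mathcal E_y$ is scalar or full. The algebras for $S$ and $S'$ commute, so one of them is scalar on the block $y$. Lemma 6.6 now gives the property.

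Each step solves a linear system of bounded size over $K$, so the algebras are defined over $K$ and have height $2^{\mathrm{poly}(n)}$. Bases adapted to the final decompositions require an extension of bounded degree for each edge. ∎

The bases in this lemma need not be orthonormal. Inner products are used only in the analysis. We now pin all chart labels, so that each $f_{v,x}$ and each algebra $\mathcal M_\alpha=\mathrm{End}(V_\alpha)$ of a part is realizable.

We will use one elementary fact about the situation of Lemma 6.7. If $\alpha$ is independent of $S'$, then the support on $\alpha\cup S'$ is $V_\alpha$ tensored with the support on $S'$. Hence every operator on $\alpha$ slides to $S$.

### 6.3 Pauli Bases

A *Pauli basis* on a space of dimension $d$ consists of $d^2$ pairwise non-proportional invertible operators. One is the identity and the others are traceless. Up to scalars, they commute and are closed under multiplication. The dual space gets the inverse transposes.

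A nonzero vector in a tensor product of such spaces is a *stabilizer vector* if the number of products of basis operators having it as an eigenvector equals the total dimension. These notions come from quantum error correction [Got, Kni].

**Lemma 6.8.** Suppose a labelled family $(E_u)$ spans $\mathcal M_\alpha$ and contains a nonzero scalar. Then its nonzero members form, up to scalars and repetitions, a Pauli basis of unitary operators. Any two such families give the same basis.

*Proof.* The families $(E_uE_w)$ and $(E_u^\dagger E_w)$ are labelled and contain multiples of all $E_u$. By Lemma 6.4, the distinct lines of the $E_u$ are orthogonal and closed under multiplication. For $E_u\ne0$, the operator $E_u^\dagger E_u$ has positive trace, so it is scalar.

The scalars $r(u,w)=|\operatorname{tr}(E_uE_wE_u^\dagger E_w^\dagger)|^2$ form a realizable matrix. Restricted to nonzero members, it has a positive row and a positive column, given by the scalar member. It is block-rank-one, so all these entries are positive. Hence every commutator has nonzero trace and is scalar.

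For a second family $(F_w)$, apply Lemma 6.4 to $(E_uF_w)$. ∎

Let $g$ be a nonzero $f_{v,x}$, scaled to norm one. A *circuit* is a minimal set $S$ of parts whose marginal $\rho_S$ differs from $\bigotimes_{\alpha\in S}\rho_\alpha$.

**Lemma 6.9.** If a circuit has two parts, then $g$ has a binary tensor factor on them. If a circuit has at least three parts, then each of them has a scalar marginal and satisfies the hypothesis of Lemma 6.8.

*Proof.* Let $\delta$ be the set of parts outside the circuit $S$. By Lemma 6.7, each $\alpha\in S$ is independent of $\delta$, so all its operators slide to $S\setminus\alpha$. It follows that $a\mapsto\operatorname{tr}_\alpha(a\rho_S)$ is injective on $\mathcal M_\alpha$.

If $S=\{\alpha,\beta\}$, independence gives $\operatorname{rank}\rho_\beta=\operatorname{rank}\rho_\alpha\cdot\operatorname{rank}\rho_\delta$. The same holds with $\alpha$ and $\beta$ exchanged. So $\rho_\delta$ has rank one, and $g$ factors.

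Now let $|S|\ge3$. Choose $\alpha,\beta\in S$ and let $\gamma=S\setminus\{\alpha,\beta\}$.

*Step 1: the marginals are scalar.* Write $\rho_S=\rho_\alpha\otimes\rho_\beta\otimes\rho_\gamma+T$. The trace of $T$ over any one part is zero.

Since $\beta$ is independent of $\gamma$, all its operators slide to $\alpha\cup\delta$. This remains true in $g'=\rho_\alpha^{-1/2}g$. Hence only scalars slide from $\beta$ to $\gamma$ in $g'$, and Lemma 6.6 makes $\beta$ and $\gamma$ independent in $g'$.

Their joint marginal in $g'$ is $d\,\rho_\beta\otimes\rho_\gamma+\operatorname{tr}_\alpha(\rho_\alpha^{-1}T)$, where $d=\dim V_\alpha$. The second term has zero partial traces, so independence forces it to vanish. By the injectivity above, $\rho_\alpha^{-1}=d\cdot1$.

*Step 2: all nonzero singular values are one.* Use normalized traces and the corresponding inner products. Rescale $\rho_S$ to a positive semidefinite $\Theta\in\bigotimes_{\alpha\in S}\mathcal M_\alpha$ whose proper marginals are identities.

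Split the parts of any such element into two nonempty sets. After transposing one side, it defines a completely positive, unital, trace-preserving map $\Psi$ between their algebras. By Idempotence, $\Psi\Psi^\dagger$ is a projection. So all nonzero singular values across the split equal $1$.

Put $r=\|\Theta\|^2$. Every split of $\Theta$ has rank $r$, and injectivity gives $\dim\mathcal M_\alpha=\dim\mathcal M_\beta=r$. Write $\Theta=\sum_{k=1}^rt_k\otimes c_k$ across the split $\alpha\beta\mid\gamma$, with both families orthonormal and $t_1=1\otimes1$. Viewed as $r\times r$ matrices, the $t_k$ satisfy
$$\sum_kt_kt_k^\dagger=\sum_kt_k^\dagger t_k=1 .$$

*Step 3: a commutative algebra.* Let $\Xi=\sum_kt_k\otimes\bar t_k$. It is obtained by contracting $\Theta\otimes\bar\Theta$ against a positive operator on $\gamma$ and its conjugate. So it is realizable and positive semidefinite. Its proper marginals are identities, and $\|\Xi\|^2=r$. Step 2 therefore applies to $\Xi$.

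Put $u_{klms}=\operatorname{tr}(t_kt_l^\dagger t_mt_s^\dagger)$. Summing the fourth powers of the singular values of the two splits $\sum_kt_k\otimes\bar t_k$ and $\sum_kt_k\otimes t_k^\dagger$ gives
$$\sum|u_{klms}|^2=r=\sum u_{klms}\,\overline{u_{mlks}} .$$
By equality in the Cauchy–Schwarz inequality, $u_{klms}=u_{mlks}$. Also $\sum\|t_kt_l^\dagger t_m\|^2=r$, so by Bessel's inequality each $t_kt_l^\dagger t_m$ lies in the span of the $t_s$. Hence
$$t_kt_l^\dagger t_m=t_mt_l^\dagger t_k . \tag{6.1}$$

By (6.1) and its adjoint, the operators $t_kt_l^\dagger$ span a commutative algebra on the space $\mathcal M_\alpha$. This algebra is realizable. For each of its minimal projections $\Pi$, equation (6.1) shows that the matrices $\Pi t_k$ are proportional. Since the $t_k$ are independent, there are $r$ minimal projections, all of rank one.

These projections have the form $E_u\otimes E_u^\dagger$ for a basis $(E_u)$ of $\mathcal M_\alpha$, which is therefore labelled. One of them is $t_1t_1^\dagger$, the projection onto the scalars. ∎

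**Lemma 6.10.** One can mark a set of parts, closed under duality, and give them Pauli bases with small entries, so that the following holds. Every nonzero $f_{v,x}$ is a product of binary tensors on its unmarked parts and a stabilizer vector on its marked parts.

*Proof.* Mark all one-dimensional parts and all members of circuits of size at least three. Then repeat two rules as long as possible. Mark the dual of a marked part. Mark a part $\alpha$ if, in some $g=f_{v,x}\ne0$, it is not independent of the set $R$ of marked parts.

In the second rule, all operators on $\alpha$ slide to $R$. Let $E$ range over the products of Pauli operators on $R$. Trace $Egg^\dagger$ over all parts except $\alpha$ and multiply by $\rho_\alpha^{-1}$. The resulting labelled family spans $\mathcal M_\alpha$ and contains $1$. So Lemma 6.8 gives every marked part a Pauli basis, which is unique and hence consistent along edges.

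At the end, fix $g$ and factor off the two-part circuits among its unmarked parts. The remaining unmarked parts contain no circuit, so each is independent of all the other unmarked parts. Its operators then slide to $R$, and it would have been marked. So no such part remains.

Let $g_R$ be the factor on $R$, of norm one. The vectors $Eg_R$ are block-rank-one by Lemma 6.4, so $|\langle g_R,Eg_R\rangle|\in\{0,1\}$. By Parseval's identity, the number of ones is the dimension. Thus $g_R$ is a stabilizer vector.

It remains to prove smallness. We describe the Pauli bases without inner products.

For a circuit $S$ with $|S|\ge3$, the tensor $\Theta$ is the sum of the scaled Pauli products supported in $S$ that fix $g$. There are $\|\Theta\|^2=\dim\mathcal M_\alpha$ of them. Any two differ on every part of $S$, because all proper marginals are scalar.

An operator on $\alpha$ slides to a unique operator on $S\setminus\alpha$, since that marginal is invertible. Expanding in the Pauli basis shows that the result is a tensor product exactly when the original is a multiple of a Pauli operator. Thus the Pauli lines form a finite set defined by a formula of bounded size in the entries of $g$. They have bounded degree over the field of the charts.

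For a part marked by the second rule, the Pauli lines are exactly the lines of operators that slide to a Pauli product on $R$. This follows from the construction and Lemma 6.4. They solve linear equations and need no further field extension. Each step multiplies heights by a constant, and there are $O(n)$ steps. ∎

Each marked part also has a stabilizer covector with small entries. Indeed, the commutator pairing on its Pauli basis is nondegenerate. A maximal commuting subset therefore has $d$ elements, and we take a common eigencovector.

### 6.4 A Symmetry of a Tensor Power

Automorphisms of powers were used for #CSP by Dyer and Richerby [DR]. Liu and Meng [LM] showed that, for #CSP, block orthogonality implies the other tractability conditions of [CC]. Here a single automorphism supplies all the closure properties that the algorithm needs.

The space $V_e^{\otimes D}$ is a sum of blocks indexed by $I_e^D$.

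**Lemma 6.11.** There are a bounded $D$, a map $c:[D]\to\{1,2,3\}$, and operators $U_e\in\mathrm{GL}(V_e^{\otimes D})$ with the following properties.

1. The change of basis $U=(U_e)$ fixes every $f_v^{\otimes D}$.
2. Each $U_e$ permutes the blocks according to a permutation $\pi_e$ of $I_e^D$.
3. The first coordinate of $\pi_e(a_{c(1)},\dots,a_{c(D)})$ is a Mal'tsev operation $m_e(a_1,a_2,a_3)$.

*Proof.* Put $\Delta_e=\sum_{y\in I_e}\Pi_y\otimes\Pi_y$. For every $e$ and $a,b\in I_e$, introduce a left symbol and a right symbol, each standing for an operator on $V_e$. In *state* $ij\in\{0,1\}^2$, the left symbol is $\Pi_a$ if $i=0$ and $\Pi_b$ if $i=1$. The right symbol is determined by $j$ in the same way.

Take a complete gate built from the $f_v$, the $\Delta_e$ and these symbols. Let $z_{ij}$ be its value in state $ij$. These four numbers form a submatrix of a realizable matrix $M$, whose rows assign labels to all left symbols and whose columns assign labels to all right symbols.

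Suppose $z_{00}z_{01}z_{10}\ne0$. Apply Lemma 6.4 to the rows of the entrywise square $|M|^2$. It shows that $\zeta=z_{00}z_{11}/(z_{01}z_{10})$ has modulus one.

The same argument applies to every matrix with the same zero pattern in the closure of the entrywise powers of $M$. These matrices form an algebraic group, and the cross ratio is a character of it. Its image is a closed subgroup of $\mathbb C^\times$ inside the unit circle, hence finite. So $\zeta$ is a root of unity. It lies in the field of the charts, so $\zeta^\nu=1$ for a bounded $\nu\ge1$ independent of the gate.

In all cases, therefore,
$$z_{01}^{\nu+1}z_{10}^{\nu+1}z_{00}=z_{11}^{\nu}z_{00}^{\nu+1}z_{01}z_{10}. \tag{6.2}$$
Let $D=2\nu+3$. List the $D$ states on each side of (6.2), starting the right-hand list with $11$. Each side defines a list of tensors on the spaces $V_e^{\otimes D}$. It consists of the $f_v^{\otimes D}$, the $\Delta_e^{\otimes D}$, and, for each symbol, the tensor product of its values in the listed states.

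Both lists are critical, since self-adjoint operators contribute equally to the two sides of the criticality equations. By (6.2) their complete gates agree. Theorem 2.1(a) gives a change of basis $U$ taking the first list to the second. It fixes $\Delta_e^{\otimes D}$, so it preserves the span of the block projections and permutes them.

Let $c$ equal $1,2,3$ at the positions of the states $01,00,10$ on the left side, respectively. The triple $(a,a,b)$ then gives the block of the left symbol for $(e,a,b)$. The triple $(b,a,a)$ gives the block of the right symbol. In state $11$ both symbols equal $\Pi_b$. Hence $m_e(a,a,b)=m_e(b,a,a)=b$. ∎

The entries of $U$ may not be small. The next lemma lets a certificate avoid listing them.

**Lemma 6.12.** The map $U$ can be chosen so that each $U_e$ is diagonal with respect to a small basis of its source and a small basis of its target.

*Proof.* Consider the critical lists $(f_v^{\otimes D},\Pi_{\mathbf y})$ and $(f_v^{\otimes D},\Pi_{\pi_e(\mathbf y)})$, where $\mathbf y$ ranges over all blocks of all edges. They are isomorphic, with reductive stabilizers $H$ and $H'$. Any isomorphism between them satisfies Lemma 6.11.

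The Lie algebras of $H$ and $H'$ are given by linear equations over the field of the charts. Choose regular semisimple elements with polynomially bounded integer coordinates in small bases. Their centralizers give maximal tori $T\subseteq H$ and $T'\subseteq H'$ whose Lie algebras have small bases.

The isomorphisms taking $T$ to $T'$ form a Galois-stable coset of the normalizer of $T$ in $H$. Project this coset to an edge $e$. We get a coset $X_e$ of an algebraic group $H_e$ of matrices of bounded size, whose identity component is a torus.

By Jordan's theorem, $H_e$ has a diagonalizable normal subgroup of bounded index. So, for a bounded $M$, the $M$-th powers in $H_e$ generate a diagonalizable, Galois-stable normal subgroup $A_e$ of bounded index. Its weight spaces are defined over an extension of bounded degree. Choose an echelon basis in each.

The image of a basis line under $U_e\in X_e$ depends only on the coset $U_eA_e$. There are boundedly many such images, so they too are defined over an extension of bounded degree. The weight spaces and these images are finite sets defined by formulas as in Theorem 2.6. Hence they are small. Choose any isomorphism taking $T$ to $T'$, and use the images of the basis lines for the target bases. ∎

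### 6.5 Evaluation from a Certificate

Let $k$ be a finite field of characteristic $p>q^{2n}$. A *certificate* for a network over $k$ consists of the following.

1. Decompositions of the edge spaces into labels and parts, with Pauli bases and stabilizer covectors on the marked parts.
2. Factorizations of all nonzero $f_{v,x}$ as in Lemma 6.10.
3. The data $c$ and $\pi_e$, and two bases of each $V_e^{\otimes D}$, such that some $U$ over $\bar k$ is diagonal in these bases and satisfies Lemma 6.11.

A certificate can be checked in polynomial time. Every check has bounded size, except for the existence of $U$. After comparing zero patterns, that condition is a system of monomial equations $u^{a_i}=c_i$ in the diagonal entries. Since $\bar k^\times$ is divisible, the system is solvable exactly when $\prod_ic_i^{z_i}=1$ for a basis of the integer relations $\sum_iz_ia_i=0$.

Number the edges $1,\dots,n$. For $x\in\prod_eI_e$, let $G_t(x)$ be the tensor obtained from the blocks $f_{v,x}$ by contracting the first $t$ edges. For $t<n$, let $Y_t(x)$ be its support on the two legs of edge $t+1$. Put
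$$F_t(x_1,\dots,x_t)=\sum_{x_{t+1},\dots,x_n}G_n(x),$$
so that $F_0=Z(N)$.

**Lemma 6.13.** Given a certificate and $x$, one can compute $Y_t(x)$ and $G_n(x)$ in polynomial time.

*Proof.* The unmarked parts form paths and cycles, which are handled by matrix multiplication. For the marked parts we use a form of stabilizer simulation [Got].

Represent the current stabilizer vector $g$ by generators of its group $\Gamma$ of Pauli products, each scaled to fix $g$. Modulo scalars, $\Gamma$ lies in a product of bounded abelian groups. All subgroups used below can therefore be computed by integer linear algebra.

The average $P$ of $\Gamma$ is an idempotent of trace $1$. It has rank one because $p$ exceeds the dimension. Its partial trace onto a set $T$ of parts is a nonzero multiple of the average of the subgroup supported in $T$. Hence the support of $g$ on $T$ is the fixed space of that subgroup.

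Let $\omega$ be a stabilizer covector on a bounded set $T$. The pairing of a part with its dual is one example. Keep those $\gamma=\gamma_T\otimes\gamma'\in\Gamma$ for which $\omega\gamma_T=\lambda\omega$ for some scalar $\lambda$, and replace each by $\lambda\gamma'$. The resulting group $\Gamma'$ fixes $\omega(g)$. If it contains a scalar other than $1$, then $\omega(g)=0$.

Otherwise the average of $\Gamma'$ is a nonzero idempotent. Contracting $P$ with the rank-one idempotent of $\omega$ gives a nonzero multiple of this average, because non-scalar Pauli products are traceless. Thus $\omega(g)$ is a nonzero stabilizer vector with group $\Gamma'$.

To track the scalar factor, maintain a product $b$ of one-part stabilizer covectors and the value $b(g)\ne0$. Initially such a product can be found at each vertex, since the Pauli translates of a nonzero covector span the dual space.

Write $b=b_T\otimes b'$. The preceding procedure finds $y=b'(g)$ up to a scalar, and $b_T(y)=b(g)$ fixes that scalar. The vectors $\gamma_Ty$ span the support of $g$ on $T$. To see this, tensor their span with the other parts. The resulting space is invariant under $P$, and the partial trace formula shows that $P$ does not vanish on it. So it contains $g$.

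If $\omega(g)\ne0$, enumerate the bounded projection of $\Gamma$ to $T$ and find $\gamma$ with $\omega(\gamma_Ty)\ne0$. The new covector is $b'\gamma'^{-1}$, and its value on $\omega(g)$ is $\omega(\gamma_Ty)$. ∎

For a fixed $t$, call the nonzero spaces $Y_t(x)$ the *support types*. Call the lines spanned by the nonzero rows $F_t(x_1,\dots,x_{t-1},\cdot)$ the *row types*. The summation stage of the next algorithm is the elimination method of Cai and Chen [CC].

**Lemma 6.14.** Given a certificate, a polynomial-time algorithm outputs $Z(N)$ or aborts. It aborts only if, for some $t$, there are more than $q^2$ support types or more than $q^2$ row types.

*Proof.* Let $m=(m_e)$. Apply the permutations $\pi_e$ coordinatewise to tuples $x^1,\dots,x^D$, obtaining $\tilde x^1,\dots,\tilde x^D$. Since $U$ cancels on contracted edges, it takes $\bigotimes_jG_t(x^j)$ to $\bigotimes_jG_t(\tilde x^j)$. Summing over the later labels also gives
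$$\prod_jF_t(x^j)=\prod_jF_t(\tilde x^j).$$
Arrange three tuples $x,y,z$ according to $c$, so that $\tilde x^1=m(x,y,z)$. Two conclusions follow.

- The relations $\{x:G_t(x)\ne0\}$ and $\{x:F_t(x)\ne0\}$ are invariant under $m$.
- The support type or row type of $m(x,y,z)$ depends only on the corresponding types of $x,y,z$.

Suppose we have a frame for a relation $R$ and can evaluate such a type function $\tau$ on $R$. Start with the types of the frame and close them under $m$, keeping one representative of each. Abort if more than $q^2$ appear. Since the frame generates $R$, this finds all types and the Mal'tsev operation induced on them.

Append $\tau$ to the tuples of the frame and to the representatives. This gives a frame for $\{(x,\tau(x)):x\in R\}$. By Theorem 2.5, we can now find $\tau(x)$ by membership tests alone. We can also compute a frame for any invariant union of type classes.

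*Finding the nonzero terms.* The relation $G_0\ne0$ is an intersection of invariant constraints of bounded arity, so we can compute its frame. We have $G_{t+1}(x)\ne0$ exactly when the pairing on edge $t+1$ does not vanish on $Y_t(x)$. Using Lemma 6.13, we obtain frames for $G_t\ne0$ for $t=1,\dots,n$ in turn.

*Summing.* Proceed from $t=n$ down to $1$. Suppose we can evaluate $F_t$ and have a frame for $F_t\ne0$. Deleting its last coordinate gives a frame for the prefixes with nonzero rows, and we compute their types.

For each type choose a spanning vector $w$ and a label $a$ with $w(a)\ne0$. If $x$ has this type, then
$$F_{t-1}(x)=F_t(x,a)\,\frac{\sum_bw(b)}{w(a)} .$$
If $x$ has no type, then $F_{t-1}(x)=0$. So evaluating $F_{t-1}$ takes membership tests and at most one evaluation of $F_t$. The relation $F_{t-1}\ne0$ is the union of the types with $\sum_bw(b)\ne0$, so we also obtain its frame.

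After $n$ steps we have $F_0$. The total time is polynomial. ∎

### 6.6 Proof of Lemma 6.2

The last step is reduction modulo a large prime, as in Koiran [Koi]. Smallness keeps the residue fields of bounded degree, so no hypothesis on the distribution of primes is needed.

Scale $\mathcal F$ so that its values lie in $\mathbb Z[\theta]$, where $\theta$ is an algebraic integer generating $K$. The coefficients of $Z(\Omega)$ have polynomially many bits.

The machine guesses a prime $p>q^{2n}$ with polynomially many bits. It requires $p$ to exceed twice the coefficient bound and not to divide the discriminant of $\theta$. Then $\mathbb Z[\theta]/(p)$ is a product of finite fields, and the images of $Z(\Omega)$ in these fields determine it.

For each of these fields, the machine guesses an extension $k$ of bounded degree, a sequence of degenerations of $\Omega$ over $k$, and the unused basis vectors to discard. If a tensor becomes zero, the value in that field is zero. Otherwise the machine guesses a certificate, checks it, and runs Lemma 6.14. It rejects if a check fails or the algorithm aborts. Each step is valid over $k$, so every accepting path outputs $Z(\Omega)$.

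It remains to exhibit an accepting path. Lemmas 3.1, 6.7, 6.10 and 6.12 give degenerations and a certificate in characteristic zero, all with small entries.

In characteristic zero, the rows of $F_t$ form a labelled family. By Lemma 6.4 there are at most $q$ row types. The marginals of the $G_t(x)$ on the legs of edge $t+1$ also form a labelled family. They are positive semidefinite, so any two nonzero ones have equal or orthogonal images. Hence there are at most $q^2$ support types.

Consider all nonzero entries of the data, the determinants of the bases, and the nonzero minors of the matrices defining the spaces $Y_t(x)$. Include also the nonzero quantities tested in checking the certificate, among them the constants $c_i$ of the monomial equations. There are $2^{\mathrm{poly}(n)}$ such numbers, each of degree and height $2^{\mathrm{poly}(n)}$. So they are units at every place above $p$, except for $2^{\mathrm{poly}(n)}$ primes $p$.

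By Chebyshev's bound, some prime with polynomially many bits avoids these exceptions and meets the machine's requirements. For each prime of $K$ above it, reduce the data at a place above that prime. The residue field has bounded degree. The degenerations and the certificate remain valid, including the relations $\prod_ic_i^{z_i}=1$.

Every support type and row type over the residue field is the reduction of one in characteristic zero. So the algorithm does not abort, and the machine accepts. ∎

## 7 Conclusion

The Block-rank-one condition was designed for non-negative weights, where a Gram matrix records the angles between rows. Two additions carry it to all Holant problems. Passing to the core of an instance supplies the conjugates that Gram matrices need. Replacing stochastic matrices by completely positive maps removes the need for a preferred basis.

Two questions remain open here. The first is whether the certificates can be found in polynomial time, which would give an FP versus #P-hard dichotomy. This includes finding the degenerations of Lemma 3.1. The second is whether the Idempotence condition is decidable from $\mathcal F$.

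## References

[AMN] A. Acuaviva, V. Makam, H. Nieuwboer, D. Pérez-García, F. Sittner, M. Walter and F. Witteveen. The minimal canonical form of a tensor network. FOCS 2023.

[BD] A. Bulatov and V. Dalmau. A simple algorithm for Mal'tsev constraints. *SIAM J. Comput.* 36, 2006.

[BG] A. Bulatov and M. Grohe. The complexity of partition functions. *Theoret. Comput. Sci.* 348, 2005.

[BPR] S. Basu, R. Pollack and M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.

[Bul] A. Bulatov. The complexity of the counting constraint satisfaction problem. *J. ACM* 60, 2013.

[BV] S. Bravyi and M. Vyalyi. Commutative version of the local Hamiltonian problem and common eigenspace problem. *Quantum Inf. Comput.* 5, 2005.

[CC] J.-Y. Cai and X. Chen. Complexity of counting CSP with complex weights. *J. ACM* 64, 2017.

[CGW1] J.-Y. Cai, H. Guo and T. Williams. A complete dichotomy rises from the capture of vanishing signatures. *SIAM J. Comput.* 45, 2016.

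[CGW2] J.-Y. Cai, H. Guo and T. Williams. The complexity of counting edge colorings and a dichotomy for some higher domain Holant problems. arXiv:1404.4020.

[CI] J.-Y. Cai and J. S. Ihm. Group action and spin representation lead to a Holant\* complexity dichotomy on domain size 3. arXiv:2610.04750.

[CLX1] J.-Y. Cai, P. Lu and M. Xia. Holant problems and counting CSP. STOC 2009.

[CLX2] J.-Y. Cai, P. Lu and M. Xia. Dichotomy for Holant\* problems with domain size 3. SODA 2013.

[CY] J.-Y. Cai and B. Young. Vanishing signatures, orbit closure, and the converse of the Holant theorem. Preprint, 2025.

[DR] M. Dyer and D. Richerby. An effective dichotomy for the counting constraint satisfaction problem. *SIAM J. Comput.* 42, 2013.

[Got] D. Gottesman. *Stabilizer Codes and Quantum Error Correction*. PhD thesis, Caltech, 1997.

[GST] J. Guan, S. Shao and Z. Tang. A dichotomy for Boolean complex Holant problems with conjugate-closed signature sets. arXiv:2609.13132.

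[Kem] G. Kempf. Instability in invariant theory. *Ann. of Math.* 108, 1978.

[KN] G. Kempf and L. Ness. The length of vectors in representation spaces. Lecture Notes in Math. 732, 1979.

[Kni] E. Knill. Non-binary unitary error bases and quantum codes. Preprint, 1996.

[Koi] P. Koiran. Hilbert's Nullstellensatz is in the polynomial hierarchy. *J. Complexity* 12, 1996.

[Kri] D. Kribs. Quantum channels, wavelets, dilations and representations of $\mathcal O_n$. *Proc. Edinb. Math. Soc.* 46, 2003.

[Li] Z. Li. A dichotomy for real symmetric ternary Holant\* on domain four. arXiv:2611.38707.

[LM] C. Liu and B. Meng. From block orthogonality to decidability in complex-weighted counting CSP. arXiv:2608.14845.

[LMW] C. Liu, B. Meng and J. Wang. A full complexity dichotomy for complex-valued Boolean Holant problems. arXiv:2610.00081.

[LW] J. Lin and H. Wang. The complexity of Holant problems over Boolean domain with non-negative weights. arXiv:1611.00975.

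[MWX] B. Meng, J. Wang and M. Xia. The $\mathrm{FP}^{\mathrm{NP}}$ versus #P dichotomy for #EO. STOC 2025.

[Pet] D. Petz. Sufficiency of channels over von Neumann algebras. *Quart. J. Math.* 39, 1988.

[PV] V. Popov and E. Vinberg. Invariant theory. In *Algebraic Geometry IV*. Springer, 1994.

[SC] S. Shao and J.-Y. Cai. A dichotomy for real Boolean Holant problems. FOCS 2020.

[Sch] A. Schrijver. Tensor subalgebras and first fundamental theorems in invariant theory. *J. Algebra* 319, 2008.
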